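# Naked singularities in the collapse of smooth collisionless radiation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Collisionless matter forms no shocks, and in Newtonian gravity it forms no singularities at all. It has therefore been a long-standing question whether smooth solutions of the Einstein–Vlasov system can develop naked singularities. We show that, for massless particles, they can. We construct infinitely many smooth, spherically symmetric, asymptotically flat initial data sets, with compactly supported distribution function, whose developments have a curvature singularity at the center, no black hole, and an incomplete future null infinity. Near the singularity the solutions are exactly self-similar. We obtain them by heteroclinic gluing of a regular static star to the singular isothermal sphere. Smoothness across the past light cone of the singularity reduces to one scalar equation, which oscillates in the gluing length because of a complex pair of spatial eigenvalues. All transversality conditions are verified analytically.

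**Running head:** Naked singularities for massless Vlasov matter

## 1 Introduction

The weak cosmic censorship conjecture asserts that singularities formed in gravitational collapse are generically hidden from distant observers [7]. Examples of naked singularities show what a proof must rule out. Their significance depends on the matter model, since dust and perfect fluids become singular even without gravity.

A collisionless gas does not have this defect, and its Newtonian version has global smooth solutions [20]. For massless particles, the gas is described by a function $f\ge0$ on the future null vectors of a spacetime with metric $g$. The function $f$ is constant along the geodesic flow, and
$$
G:=\mathrm{Ric}-\tfrac12Rg=8\pi T,\qquad T_{ab}=\int f\,p_ap_b\,\frac{d^3p}{|p|},\tag{1.1}
$$
where the integral is written in an orthonormal frame. Small data disperse, for both massive and massless particles [21, 28]. For massive particles in spherical symmetry, a first singularity outside the trapped region can only occur at the center [22, 9]. Whether one does occur is a basic open problem of the theory; see the review [1]. Simulations of critical collapse found no such singularities [2], and the non-spherical numerical candidates of [27] were later found to form black holes [10].

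**Naked Singularities: Rough vs. Smooth.** Christodoulou constructed naked singularities for dust [5] and for a scalar field [6]. The scalar field examples, like the vacuum examples of Rodnianski and Shlapentokh-Rothman [25], have limited regularity on the past light cone of the singularity. Guo, Hadžić and Jang [12], following Ori and Piran [19], obtained smooth examples for perfect fluids with sufficiently small sound speed.

For (1.1), Martín-García and Gundlach [17] reduced the self-similar problem and computed solutions depending on a free function. The closest rigorous results we know are those of Rendall and Velázquez [23, 24]. They constructed singular self-similar solutions and made them asymptotically flat, but their $f$ is a measure concentrated on a lower-dimensional set, as for dust. To our knowledge, no naked singularity has been constructed for collisionless matter with bounded $f$.

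**Our Contributions.** We construct naked singularities for (1.1) from $C^\infty$ data. The method comes from the work of Goh and Scheel [11] on pattern-forming fronts. Using a form of Lin's method [15], they glue a *free front*, which converges to an equilibrium, to a *preparation front*, which is carried away from that equilibrium by a trigger. Complex spatial eigenvalues make the matching condition wind along a logarithmic spiral as the distance $L$ between the fronts grows.

We find the same structure in (1.1), with the logarithm of a similarity variable $x$ as the spatial variable.

- The equilibrium is the singular isothermal sphere. Its leading eigenvalues are $\nu,\bar\nu$, where $\nu=\frac12(-3+\mathrm i\sqrt{47})$.
- The free front is the regular static star, placed at $x\sim \mathrm e^{-L}$.
- The trigger is $x$ itself, which switches on the time-dependent terms. The preparation front is the isothermal sphere, followed up to the light cone $x=1$ and beyond.

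For each large $L$ we glue these pieces into a profile. The profile gives a smooth solution of (1.1) if one number, the defect in the blueshift along the light cone, vanishes. This number has the form
$$
\mathrm{Re}\big(c_*\mathrm e^{\nu L}\big)+o\big(\mathrm e^{-3L/2}\big),\qquad c_*\neq0,
$$
so it vanishes for infinitely many $L$.

Our problem differs from [11] in three ways. The free front arrives along the leading eigenspace, so $\nu$ replaces a difference of eigenvalues. The equations are nonlocal, since particles cross all scales. Finally, the analogues of the transversality and Melnikov hypotheses of [11] have to be proved.

Matching a static core to a singular steady state is itself a known route to self-similar blow-up. It underlies Hunter's isothermal collapse solutions [14], established by Sandine [26], and the construction for the supercritical heat equation in [8]. In those problems the profile solves an ordinary differential equation.

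**Outline.** Section 2 describes the two static solutions. Section 3 derives the profile equations and states the main result. Section 4 contains the proof, and Section 5 discusses what remains open.

## 2 Examples and sketch of main result

Throughout, $r$ is the area radius and $m$ is the Hawking mass, so that $1-2m/r=g(\nabla r,\nabla r)$.

### 2.1 The singular isothermal sphere

In a static spacetime, let $f$ be a function of the conserved particle energy. Then $T$ is that of a fluid with density $\rho$ and pressure $\rho/3$. Put $P=\frac74(1-2m/r)$ and $Z=\frac{56\pi}{3}r^2\rho$. With a dot denoting $d/d\log r$, the Tolman–Oppenheimer–Volkoff equations become
$$
\dot P=\tfrac74-P-\tfrac34Z,\qquad \dot Z=\frac{Z\,(8P-7-Z)}{2P}.\tag{2.1}
$$
The equilibrium $(1,1)$ has eigenvalues $\nu/2$ and $\bar\nu/2$. It is the classical singular solution [18, 3],
$$
g=7y^2(-dt^2+dy^2)+y^4g_{S^2},\qquad r=y^2.\tag{2.2}
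$$
A particle falling to radius $r$ is blueshifted by a factor proportional to $r^{-1/2}$. A bounded $f$ can therefore carry a density proportional to $r^{-2}$.

### 2.2 The regular star

The solution with a regular center is the branch in $Z>0$ of the unstable manifold of $(\frac74,0)$. Its convergence to (2.2) is well known [16, 13]. We also need the inequality in the next lemma, which says that the star has no photon sphere.

**Lemma 2.1.** *This orbit converges to $(1,1)$, and $12P-7-Z>0$ along it.*

*Proof.* The function $\mathcal V=\frac{16}3(P-\log P)+Z-\log Z$ is proper on the positive quadrant, and
$$
P\dot{\mathcal V}=-\tfrac{16}3(P-1)^2-\tfrac12(Z-1)^2 .
$$
This gives convergence. Next, $K=7-4P-Z$ tends to zero as $r\to0$ and satisfies $\dot K=(\frac Z{2P}-1)K+Z^2/P$. Hence $K>0$.

Suppose that $12P-7-Z$ has a first zero. Its derivative there is $14-8Z$, so $Z\ge\frac74$. On the half-line $12P=7+Z$, $Z\ge\frac74$, the function $\mathcal V$ increases with $Z$. Thus $\mathcal V\ge\mathcal V(\frac{35}{48},\frac74)$ at this zero.

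At the first time that $Z=\frac74$, the inequalities $\dot Z\ge0$ and $K>0$ give $1<P<\frac{21}{16}$. From that time on,
$$
\mathcal V<\mathcal V(\tfrac{21}{16},\tfrac74)=\mathcal V(\tfrac{35}{48},\tfrac74)+\tfrac{16}3\big(\tfrac7{12}-\log\tfrac95\big).
$$
Since $\frac7{12}<0.584<\log\frac95$, this is a contradiction. ∎

Our solutions resemble (2.2) for $t<0$, with the region $y\lesssim \mathrm e^{-L}|t|$ replaced by the regular star. The star shrinks slowly compared with its light-crossing time and reaches zero size at $t=0$.

## 3 Self-similar formulation

### 3.1 Profile equations

For $\tau\in\mathbb R$, $\mathbf x\in\mathbb R^3$ and $x=|\mathbf x|\le2$, consider
$$
g=r^2\big(7\bar g+g_{S^2}\big),\qquad \bar g=\frac{-d\tau^2+(\beta(x)\,dx-x\,d\tau)^2}{x^2},\qquad r=\frac{\mathrm e^{-2\tau}x^2}{\sqrt{Z(x)}}.\tag{3.1}
$$
When $\beta=Z=1$ this is (2.2), with $t=-\mathrm e^{-\tau}$ and $y=x\mathrm e^{-\tau}$. The advantage of this gauge is that the particle orbits in the reduced phase space are the same for all $\beta$ and $Z$. Only their timing changes.

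For a radial function $w$ and a direction $\omega\in S^2$, define
$$
D[w](\mathbf x,\omega)=\int_0^1\big[w(|\lambda\mathbf x-(1-\lambda)\omega|)-w(1)\big]\frac{d\lambda}\lambda .
$$
This depends only on $x$ and $\mu=\omega\cdot\mathbf x/x$. Differentiating under the integral gives
$$
(\mathbf x+\omega)\cdot\nabla_{\mathbf x}D[w]=\Big[(x+\mu)\partial_x+\frac{1-\mu^2}x\partial_\mu\Big]D[w]=w(x)-w(1).\tag{3.2}
$$
We write $\langle\cdot\rangle$ for the average over $\omega$, and set
$$
M=\langle \mathrm e^{4D[\beta]}\rangle,\qquad \alpha=1/\beta,\qquad \partial=x\frac d{dx}.
$$
In this section a prime denotes $\alpha\partial$. The profile equations for $(S,Z,\beta)$ are
$$
\begin{aligned}
Z'&=4(\alpha-S)Z,\\
S'&=\tfrac74-S^2-\tfrac34ZM+3x^2(S-1)^2,\\
\alpha'&=\alpha^2-7+6\big[S'+2S^2-\alpha S\big]-6x^2\big[S'+2(S-1)^2+\alpha(S-1)\big].
\end{aligned}\tag{3.3}
$$

Fix $0\le\Phi\in C_c^\infty(0,\infty)$ with $\int\Phi(s)s^3ds=3/(224\pi^2)$. Let $|p|$ and $\omega$ be the energy and direction of a particle relative to the slices of constant $\tau$. Set
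$$
f=\Phi(\mathcal E),\qquad \mathcal E=\frac rx\,\mathrm e^{\tau-D[\beta]}\,|p|.\tag{3.4}
$$

**Proposition 3.1.** *Let $S$, $\beta$ and $Z/x^2$ be smooth even functions on $[-2,2]$, the last two positive, with $7\beta(0)^2=1$. If (3.3) holds and*
$$
\beta(1)=1,\tag{3.5}
$$
*then (3.1) and (3.4) define a smooth solution of (1.1) on $\mathbb R\times\{|\mathbf x|\le2\}$.*

*Proof.* The metric is smooth at the center, because $r^2/x^2$ and $(7\beta^2-1)/x^2$ are smooth. We measure $\omega$ in the smooth frame given by the symmetric square root of the spatial metric. Then $f$ is smooth as well.

The fields $e_1=\alpha\partial$ and $e_0=x(\partial_\tau+e_1)$ are orthonormal for $\bar g$, and $[e_0,e_1]=-\alpha e_0$. Therefore
$$
\bar\nabla_{e_0}e_0=-\alpha e_1,\qquad\bar\nabla_{e_0}e_1=-\alpha e_0,\qquad\bar\nabla_{e_1}e_j=0,\qquad \bar R=2(\alpha'-\alpha^2).
$$
By conformal invariance, null geodesics of $g$ project to geodesics of $\bar g$ with velocity $r|p|(e_0+\mu e_1)$. Along them,
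$$
\frac{dx}{d\tau}=\alpha(x+\mu),\qquad\frac{d\mu}{d\tau}=\alpha\frac{1-\mu^2}x,\qquad\frac d{d\tau}\log\frac{r|p|}x=-\alpha .
$$
By (3.2) and (3.5), $dD[\beta]/d\tau=1-\alpha$. Thus $\mathcal E$ is conserved and $f$ solves the Vlasov equation. In particular, $T$ is trace-free and divergence-free. Integrating in $|p|$ gives $8\pi T(e_0,e_0)=3ZM$.

The first equation in (3.3) gives $e_1\log r=2S$ and $e_0\log r=2x(S-1)$. It follows that
$$
\begin{aligned}
G(e_0,e_0)&=7-4S'-4S^2+12x^2(S-1)^2,\\
7r^2R&=\bar R+14-6\,\bar\Box r/r,\\
\bar\Box r/r&=2[S'+2S^2-\alpha S]-2x^2[S'+2(S-1)^2+\alpha(S-1)].
\end{aligned}
$$
The other two equations in (3.3) therefore say that $Q=r^2(G-8\pi T)$ has $Q(e_0,e_0)=0$ and is trace-free.

By the Bianchi identity and conformal invariance, $Q$ is divergence-free for the product metric $7\bar g+g_{S^2}$. With $Q_{ij}=Q(e_i,e_j)$, this reads
$$
e_1Q_{01}=2\alpha Q_{01},\qquad e_1Q_{11}=\alpha Q_{11}+e_0Q_{01}.
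$$
Smoothness at the center gives $Q_{ij}=O(x^4)$. The first equation makes $Q_{01}/x^2$ independent of $x$, so $Q_{01}=0$. The second then makes $Q_{11}/x$ independent of $x$, so $Q_{11}=0$. The angular part of $Q$ vanishes because the trace does. ∎

### 3.2 Spectral properties

Let $U=(S,\log Z,\beta)$ and $U_*=(1,0,1)$. System (3.3) has the form
$$
\partial U=F_0(U)+x^2F_1(U,x)+(M-1)Z\,F_2(U,x),\tag{3.6}
$$
where the $F_j$ are smooth functions of $(S,Z,\beta,x^2)$ for $\beta>0$, and $F_0(U_*)=F_1(U_*,x)=0$. Write $Y=(a,z,w)$ for a variation of $U$, and put $d[w]=\langle D[w]\rangle$. The linearization at $U_*$ is
$$
\begin{gathered}
(\partial+2)a=-\tfrac34z-3d[w],\qquad \partial z=-4(a+w),\\
(\partial+4)w=-6(\partial+3)a+6x^2(\partial+1)a.
\end{gathered}\tag{3.7}
$$
Dropping $d[w]$ and the $x^2$ term, we find that $A_*=DF_0(U_*)$ has characteristic polynomial $(\lambda+3)(\lambda^2+3\lambda+14)$. Its eigenvalues are $-3$, $\nu$ and $\bar\nu$. An eigenvector for $\nu$ has $w\ne0$, since $w=0$ forces $a=0$ and then $z=0$.

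A regular center corresponds to $(S,Z,\beta)=(\sqrt7/2,0,1/\sqrt7)$. There $DF_0$ has a limit $A_{\rm c}$, with eigenvalues $0,-1,-1$.

**Lemma 3.2.** *The equation $\xi\,dU/d\xi=F_0(U)$ has a solution $U_{\rm ff}$ on $(0,\infty)$ with $\inf S^2>7/12$ and with $\beta$ between two positive constants. It satisfies*
$$
\begin{aligned}
\big(S,\log(Z/\xi^2),\beta\big)&=\big(\sqrt7/2,\,0,\,1/\sqrt7\big)+O(\xi^2),&&\xi\to0,\\
U_{\rm ff}&=U_*+\mathrm{Re}(\xi^\nu\mathbf e)+O(\xi^{-2}),&&\xi\to\infty,
\end{aligned}
$$
*where $A_*\mathbf e=\nu\mathbf e$ and $\mathbf e\ne0$. Both expansions may be differentiated.*

*Proof.* Given a solution of (2.1), set
$$
S=\sqrt P,\qquad 4\alpha S=12P-7-Z,\qquad d\log\xi=\frac{\alpha}{2S}\,d\log r .
$$
Substitution shows that this solves (3.3) with $M=1$ and without the $x^2$ terms. For the regular star, $\alpha>0$ by Lemma 2.1, and $\alpha$ has positive limits at both ends. The first expansion describes the unstable manifold of $(\frac74,0)$, after normalizing $\xi$. The second describes a nonconstant orbit converging to a planar hyperbolic focus, for which the leading coefficient cannot vanish. ∎

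### 3.3 Statement of main result

**Definition 3.3.** Cauchy data for (1.1) on $\mathbb R^3$ are *regular* if they are smooth, spherically symmetric and Schwarzschild outside a compact set, if $2m<r$ for $r>0$, and if $f$ has compact support disjoint from $\{p=0\}$.

We use the standard local theory: such data have a unique smooth maximal globally hyperbolic development, and the local existence time is controlled by finitely many derivatives of the data together with bounds on the momentum support [4]; see also [28].

Following [7], we call future null infinity *incomplete* if there is an outgoing null cone, extending to $r=\infty$, with the following property. The ingoing radial null geodesics which leave it with $\dot r=-1$ have uniformly bounded future affine length.

**Theorem 1.** *There is a sequence of smooth, spherically symmetric, self-similar solutions $(g_n,f_n)$ of (1.1). In null coordinates $(u,v)$, each is defined on the region $u<0$ outside a regular center, and has the following properties.*

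1. *The center ends at $\mathcal O=(0,0)$ after finite proper time. If $t<0$ is proper time along the center, measured from $\mathcal O$, then*
$$
\rho=\frac{K_n}{t^2},\qquad \mathrm{Ric}_{ab}\mathrm{Ric}^{ab}=\frac43\Big(\frac{8\pi K_n}{t^2}\Big)^2,\qquad \lim_{n\to\infty}\frac{K_{n+1}}{K_n}=\mathrm e^{4\pi/\sqrt{47}} .
$$
2. *The function $f_n$ is bounded, and $2m/r\le2/3$ everywhere.*
3. *The metric extends continuously to the outgoing null cone $\{u=0,\ v>0\}$ of $\mathcal O$, on which $r$ takes every positive value.*
4. *There are regular Cauchy data whose maximal future development agrees with $(g_n,f_n)$ near $\mathcal O$. In this development $2m<r$ for $r>0$, every outgoing radial null geodesic reaches $r=\infty$, and future null infinity is incomplete.*

## 4 Proof of Main Theorem

### 4.1 Variational set-up

We first solve (3.3) without the condition (3.5), and impose that condition afterwards. The steps are as follows.

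- **Section 4.2 (Transversality):** analyze the linear problem (3.7).
- **Section 4.3 (Gluing):** solve (3.3) for every large gluing length.
- **Section 4.4 (Bifurcation equation):** solve (3.5) and prove smoothness.
- **Section 4.5 (Exterior region):** continue the solution to the future cone of $\mathcal O$.
- **Section 4.6 (Asymptotic flatness):** truncate the data.

**Lemma 4.1.** *Let $0\le\varepsilon\le1$ and $\gamma\in\{\frac34,\frac32\}$. Suppose $|w|+|\partial w|\le(\varepsilon+x)^{-\gamma}$ on $(0,2]$, and put $b=x\sqrt{1-\mu^2}$. Then, with $C$ independent of $\varepsilon$,*
$$
|D[w]|\le C\quad\text{if }\gamma=\tfrac34,\qquad |D[w]|\le C(\varepsilon+b)^{-1/2}\quad\text{if }\gamma=\tfrac32 .
$$
*In both cases $d[w]\in C^1$ and $|d[w]|+|\partial d[w]|\le Cx^{-1/2}$. If $w_n\to w$ in $C^1_{\rm loc}(0,2]$ under such a bound, then $d[w_n]\to d[w]$ locally uniformly.*

*Proof.* Let $\mathbf y=\lambda\mathbf x-(1-\lambda)\omega$. For $\lambda\le\frac14$ we have $|\mathbf y|\ge\frac14$ and $|w(|\mathbf y|)-w(1)|\le C\lambda$. For $\lambda\ge\frac14$ we have $|\mathbf y|^2=\lambda^2(b^2+s^2)$, where $s=1/\lambda-1-x\mu\in[-2,5]$. Integration in $s$ gives the bounds on $D[w]$, and also $|\nabla_{\mathbf x}D[w]|\le Cb^{-\gamma}$. Since $(1-\mu^2)^{-3/4}$ is integrable, the remaining claims follow by averaging and dominated convergence. ∎

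Put $\varepsilon=\mathrm e^{-L}$, $U^\varepsilon(x)=U_{\rm ff}(x/\varepsilon)$ and $U^0=U_*$. We seek $U=U^\varepsilon+Y$. For $\varepsilon\geq0$, let $\mathcal X_\varepsilon\subset C^1((0,2],\mathbb R^3)$ and $\mathcal Y_\varepsilon\subset C^0((0,2],\mathbb R^3)$ be the spaces with norms
$$
\|Y\|_{\mathcal X_\varepsilon}=\sup\frac{|Y|+|\partial Y|}{\theta_\varepsilon},\qquad\|h\|_{\mathcal Y_\varepsilon}=\sup\frac{|h|}{\theta_\varepsilon},\qquad\theta_\varepsilon=\frac{x^2}{(\varepsilon+x)^{11/4}} .
$$
Lemma 3.2 gives
$$
Z^\varepsilon\le C(\varepsilon+x)^{3/4}\theta_\varepsilon.\tag{4.1}
$$
Let $A_\varepsilon(x)$ be the $U$-derivative of $F_0+x^2F_1$ at $U^\varepsilon$, and define
$$
\mathcal L_\varepsilon Y=\partial Y-A_\varepsilon Y-4Z^\varepsilon F_2(U^\varepsilon,x)\,d[w].
$$
The equation $\mathcal L_0Y=0$ is (3.7).

**Lemma 4.2.** *For $0\le\varepsilon\le1$, the operator $\partial-A_\varepsilon:\mathcal X_\varepsilon\to\mathcal Y_\varepsilon$ has a uniformly bounded inverse, and $\mathcal L_\varepsilon$ is Fredholm of index zero.*

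*Proof.* We have $A_\varepsilon=A_{\rm c}+O(x^2/\varepsilon^2)$ for $x\le\varepsilon$, and $A_\varepsilon=A_*+O((\varepsilon/x)^{3/2}+x^2)$ for $x\ge\varepsilon$. The errors have uniformly bounded integrals against $dx/x$. By Gronwall's inequality, the evolution operator satisfies
$$
|\Gamma_\varepsilon(x,\tilde x)|\le C\Big(\frac{\varepsilon+\tilde x}{\varepsilon+x}\Big)^{3/2},\qquad 0<\tilde x\le x\le2 .
$$
Hence the only solution of $(\partial-A_\varepsilon)Y=h$ in $\mathcal X_\varepsilon$ is
$$
Y(x)=\int_0^x\Gamma_\varepsilon(x,\tilde x)h(\tilde x)\,\frac{d\tilde x}{\tilde x},\tag{4.2}
$$
and it satisfies $\|Y\|_{\mathcal X_\varepsilon}\le C\|h\|_{\mathcal Y_\varepsilon}$.

The nonlocal term is compact by the Arzelà–Ascoli theorem. Indeed, for fixed $\varepsilon>0$ the functions $d[w]$ with $\|Y\|_{\mathcal X_\varepsilon}\le1$ are bounded and uniformly Lipschitz on $[0,2]$. For $\varepsilon=0$ they are bounded and locally uniformly Lipschitz, and (4.1) supplies a factor $x^{3/4}$. ∎

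### 4.2 Transversality

The next result replaces the intersection and Melnikov hypotheses of [11].

**Proposition 4.3.** *The operator $\mathcal L_0:\mathcal X_0\to\mathcal Y_0$ is invertible. For each $\zeta\in\mathbb C$, system (3.7) has a unique solution $Y_\zeta\in\mathrm{Re}(\zeta x^\nu\mathbf e)+\mathcal X_0$. Its last component satisfies*
$$
w_\zeta(1)=\mathrm{Re}(c_*\zeta)\qquad\text{for some }c_*\ne0 .
$$

*Proof.* Let $Y$ solve (3.7) with $|Y|+|\partial Y|\le Cx^{-\gamma}$, where $\gamma\in\{\frac34,\frac32\}$. By Lemma 4.1 and the equations, $Y\in C^2$ and $|\partial^2Y|\le Cx^{-\gamma}$. Set
$$
W=(\partial+1)w,\qquad V=(\partial+3)(\partial+1)a .
$$

*Step 1: plane waves.* We claim that
$$
W-\partial(\partial+1)d[w]=w(1)-\int_0^1c^2\,\frac{W(x)-W(c)}{x^2-c^2}\,dc.\tag{4.3}
$$
Suppose first that $w$ is even and $C^2$ across the origin. Then $w(|\mathbf y|)$ is the average of $W(\mathbf n\cdot\mathbf y)$ over $\mathbf n\in S^2$. Inserting this in the definition of $d[w]$ gives
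$$
(\partial+1)d[w]=\frac12\int_{-1}^1\int_0^1\big[W(\lambda x+(1-\lambda)c)-W(c)\big]\frac{d\lambda}\lambda\,dc .
$$
Consequently,
$$
\partial(\partial+1)d[w]=\frac x2\int_{-1}^1\frac{W(x)-W(c)}{x-c}\,dc=x^2\int_0^1\frac{W(x)-W(c)}{x^2-c^2}\,dc .
$$
Writing $x^2=(x^2-c^2)+c^2$ and using $\int_0^1W=w(1)$ gives (4.3). For singular $w$, cut it off at scale $\delta$ near the origin and let $\delta\to0$. Both sides of (4.3) converge as distributions, by Lemma 4.1 and the bound $c^2|W(c)|\le Cc^{1/2}$.

Eliminating $z$ from (3.7) gives $(\partial+3)(\partial-1)a=3w-3\partial d[w]$. Apply $\partial+1$ to this equation and to the last equation of (3.7). The result is
$$
\begin{aligned}
(\partial+4)W&=-6(1-x^2)V,\\
(\partial-1)V&=3w(1)-3\int_0^1c^2\,\frac{W(x)-W(c)}{x^2-c^2}\,dc .
\end{aligned}\tag{4.4}
$$

*Step 2: continuation to complex $x$.* For $x\in\mathbb C\setminus[-1,1]$, define
$$
q(x)=-\int_0^1\frac{c^2\,dc}{x^2-c^2},\qquad \mathcal C(x)=\int_0^1\frac{c^2W(c)\,dc}{x^2-c^2}.
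$$
Regarding $\mathcal C$ as given, consider the linear differential equation
$$
(\partial+4)W=-6(1-x^2)V,\qquad(\partial-1)V=3qW+3\mathcal C+3w(1).\tag{4.5}
$$
The functions $q$ and $\mathcal C$ are even, holomorphic, and real on $(1,\infty)$ and on the imaginary axis. Since $W\in C^1$, they extend continuously to the closed first quadrant without $\{0,1\}$, with at most logarithmic growth at $1$. Near $0$ we have $q=1+O(|x|)$ and $\mathcal C=O(1+|x|^{1-\gamma})$.

Solve (4.5) in the quadrant, starting from the values of $(W,V)$ at $x=3/2$. The logarithmic singularity is integrable, so the solution extends continuously to the positive real axis. On $(0,2]$ the original functions solve the boundary form of (4.5), by (4.4). By uniqueness, they are the boundary values of the complex solution.

We have thus extended $(W,V)$ to the quadrant, with real values on $(0,\infty)$. Gronwall's inequality along circular arcs gives $|W|+|V|\le C|x|^{-\gamma}$ near $0$.

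The function $\varrho(k)=\mathrm{Im}\,(W,V)(\mathrm ik)$ solves the homogeneous form of (4.5) for $k>0$. As $k\to0$, this system is
$$
k\frac{d\varrho}{dk}=\left[\begin{pmatrix}-4&-6\\3&1\end{pmatrix}+O(k)\right]\varrho ,
$$
and the constant matrix has eigenvalues $\nu,\bar\nu$. Hence
$$
\varrho\equiv0\qquad\text{or}\qquad|\varrho(k)|\asymp k^{-3/2}\ \text{ as }k\to0.\tag{4.6}
$$

Near infinity, put $\tilde V=x^2V$. Then (4.5) becomes
$$
(\partial+4)W=6(1-x^{-2})\tilde V,\qquad(\partial-3)\tilde V=3x^2qW+3x^2\mathcal C+3x^2w(1).\tag{4.7}
$$
Here $x^2q$ and $x^2\mathcal C$ are real power series in $x^{-2}$, and $3x^2q\to-1$. So infinity is a regular singular point, with exponents $2$ and $-3$. In particular, $W=O(|x|^2\log|x|)$.

*Step 3: the case $\varrho\equiv0$.* Reflection in both axes extends $W$ and $V$ to even holomorphic functions on $\mathbb C\setminus\{0\}$. They are $O(|x|^{-3/2})$ at the origin, hence entire. The growth bound gives $W=c_0+c_2x^2$. The first equation of (4.4) forces $c_0=-\frac32c_2$ and $V=c_2$. The second then reads $-c_2=3w(1)-c_2$. Therefore
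$$
\varrho\equiv0\quad\Longrightarrow\quad W=c_2\big(x^2-\tfrac32\big),\quad V=c_2,\quad w(1)=0.\tag{4.8}
$$

*Step 4: invertibility.* Let $Y\in\ker\mathcal L_0$, so that $\gamma=\frac34$. Then $\varrho\equiv0$ by (4.6), and (4.8) applies. Since $xw\to0$ at the origin,
$$
0=w(1)=\int_0^1W=-\tfrac76c_2 .
$$
Thus $W=V=0$. The bound $O(x^{-3/4})$ gives $w=a=0$, and then $z=0$. By Lemma 4.2, $\mathcal L_0$ is invertible. By Lemma 4.1, $\mathcal L_0\mathrm{Re}(\zeta x^\nu\mathbf e)=O(x^{-1/2})$ belongs to $\mathcal Y_0$. So $Y_\zeta$ exists, is unique, and is real-linear in $\zeta$.

*Step 5: the coefficient $c_*$.* Suppose that $w_\zeta(1)=0$ for every $\zeta$. The last term of (4.7) is then absent. The exponents $0,-2,-4,\dots$ avoid $2$ and $-3$, so (4.7) has a particular solution which is a real power series in $x^{-2}$. For the same reason, the homogeneous system has a real even solution of order $x^2$ and a real odd solution of order $x^{-3}$.

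Only the odd solution contributes to $\varrho$, and it does not depend on $\zeta$. The real-linear map $\zeta\mapsto\varrho$ therefore has rank at most one, and vanishes at some $\zeta\ne0$. For this $\zeta$, (4.8) shows that $W$ is bounded near the origin. On the other hand,
$$
W=\mathrm{Re}\big(\zeta(\nu+1)\mathbf e_w\,x^\nu\big)+O(x^{-3/4}),
$$
where the $w$-component $\mathbf e_w$ of $\mathbf e$ is nonzero. This is a contradiction. ∎

### 4.3 Gluing

**Lemma 4.4.** *For small $\varepsilon$, the operators $\mathcal L_\varepsilon$ have uniformly bounded inverses. Suppose that $\varepsilon_n\to0$, that $h_n$ is bounded in $\mathcal Y_{\varepsilon_n}$, and that $h_n\to h$ locally uniformly. Then $\mathcal L_{\varepsilon_n}^{-1}h_n\to\mathcal L_0^{-1}h$ in $C^1_{\rm loc}(0,2]$.*

*Proof.* Suppose $Y_n$ is bounded in $\mathcal X_{\varepsilon_n}$ and $\mathcal L_{\varepsilon_n}Y_n=h_n$, with $h_n$ as stated. By Lemma 4.1, the functions $d[w_n]$ are uniformly bounded, and a subsequence converges locally uniformly. Dominated convergence in (4.2), together with the equation, gives $Y_n\to Y$ in $C^1_{\rm loc}$ along this subsequence, with $Y\in\mathcal X_0$. By Lemma 4.1 again, $\mathcal L_0Y=h$. So $Y=\mathcal L_0^{-1}h$, and the whole sequence converges.

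Now suppose that $\|Y_n\|_{\mathcal X_{\varepsilon_n}}=1$ and $\|h_n\|_{\mathcal Y_{\varepsilon_n}}\to0$. Then $Y=0$, so $d[w_n]\to0$ boundedly and locally uniformly. By (4.1), the nonlocal term tends to zero in $\mathcal Y_{\varepsilon_n}$. Lemma 4.2 gives $\|Y_n\|_{\mathcal X_{\varepsilon_n}}\to0$, a contradiction. Thus $\mathcal L_\varepsilon$ is uniformly bounded below for small $\varepsilon$, and it is invertible because its index is zero. ∎

**Proposition 4.5.** *For small $\varepsilon>0$, system (3.3) has a solution $U=U^\varepsilon+Y^\varepsilon$ on $(0,2]$, continuous in $\varepsilon$, with $\|Y^\varepsilon\|_{\mathcal X_\varepsilon}\le C\varepsilon^{3/2}$.*

*Proof.* Write (3.6) as $\mathcal L_\varepsilon Y=R_\varepsilon+\mathcal N_\varepsilon(Y)$, where $\mathcal N_\varepsilon(0)=0$ and
$$
R_\varepsilon=x^2F_1(U^\varepsilon,x)+\big\langle \mathrm e^{4D[\beta^\varepsilon]}-1\big\rangle Z^\varepsilon F_2(U^\varepsilon,x).
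$$
By Lemma 3.2, the quantities $F_1(U^\varepsilon,x)$, $\beta^\varepsilon-1$ and $\partial\beta^\varepsilon$ are $O(\varepsilon^{3/2}(\varepsilon+x)^{-3/2})$. Lemma 4.1 gives
$$
|D[\beta^\varepsilon]|\le C\varepsilon,\qquad\langle|D[\beta^\varepsilon]|\rangle\le C\varepsilon^{3/2}(\varepsilon+x)^{-1/2}.
$$
With (4.1), this yields $\|R_\varepsilon\|_{\mathcal Y_\varepsilon}\le C\varepsilon^{3/2}$.

On a ball $\|Y\|_{\mathcal X_\varepsilon}\le C_1\varepsilon^{3/2}$, we have $\sup|Y|=O(\varepsilon^{3/4})$ and $\sup|D[\beta^\varepsilon+w]|=O(\varepsilon)$. The derivative of $\mathcal N_\varepsilon$ in a direction $\tilde Y$ is therefore bounded pointwise by
$$
C\varepsilon^{3/4}\big(|\tilde Y|+Z^\varepsilon\sup|D[\tilde w]|\big)\le C\varepsilon^{3/4}\theta_\varepsilon\|\tilde Y\|_{\mathcal X_\varepsilon}.
$$
For $C_1$ large and then $\varepsilon$ small, the map $Y\mapsto\mathcal L_\varepsilon^{-1}(R_\varepsilon+\mathcal N_\varepsilon(Y))$ is a contraction of this ball. For $\varepsilon>0$ the norms are locally uniformly equivalent, and the map depends continuously on $\varepsilon$. So does its fixed point. ∎

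### 4.4 The bifurcation equation

**Proposition 4.6.** *The solution of Proposition 4.5 satisfies*
$$
\beta(1)-1=\mathrm{Re}\big(c_*\mathrm e^{\nu L}\big)+o\big(\mathrm e^{-3L/2}\big),\qquad L\to\infty .
$$

*Proof.* Take any sequence $\varepsilon\to0$ along which $\varepsilon^{-\nu-3/2}$ converges to a point $\zeta$ of the unit circle. By Lemma 3.2, $\varepsilon^{-3/2}(U^\varepsilon-U_*)\to\mathrm{Re}(\zeta x^\nu\mathbf e)$ in $C^1_{\rm loc}$. By Lemma 4.1,
$$
\varepsilon^{-3/2}R_\varepsilon\to-\mathcal L_0\mathrm{Re}(\zeta x^\nu\mathbf e)
$$
locally uniformly, while $\varepsilon^{-3/2}\mathcal N_\varepsilon(Y^\varepsilon)\to0$ in norm. Lemma 4.4 gives $\varepsilon^{-3/2}(U-U_*)\to Y_\zeta$. Evaluate the last component at $x=1$ and apply Proposition 4.3. ∎

Since $c_*\ne0$, the intermediate value theorem gives solutions of (3.5) at
$$
L_n=L_*+\frac{2\pi n}{\sqrt{47}}+o(1)\tag{4.9}
$$
for a constant $L_*$ and all large $n$. It remains to check the smoothness required in Proposition 3.1.

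**Lemma 4.7.** *The functions $S$, $\beta$ and $\log(Z/x^2)$ extend to smooth even functions on $[-2,2]$.*

*Proof.* Let $\tilde U=(S,\log(Z/x^2),\beta)$. By construction $\tilde U=\tilde U(0)+x^2X$ with $X$ bounded, and we extend $X$ evenly. Taylor expansion in (3.6) gives
$$
\partial X+(2-A_{\rm c})X=\mathcal H(x,xX,M),
$$
with $\mathcal H$ smooth. Denote the right side by $h(x)$. Since $X$ is bounded,
$$
X(x)=\int_0^1\lambda^{1-A_{\rm c}}h(\lambda x)\,d\lambda .
$$
The function $h$ is continuous, so $X\in C^0$.

Suppose $X\in C^k$. The equation gives $(xX)_x=X+\partial X\in C^k$, so $xX$ and $\beta$ belong to $C^{k+1}$. An even $C^{k+1}$ function defines a radial $C^{k+1}$ function on $\mathbb R^3$. For $1\le j\le k+1$,
$$
\nabla_{\mathbf x}^jD[\beta]=\int_0^1\lambda^{j-1}(\nabla^j\beta)(\lambda\mathbf x-(1-\lambda)\omega)\,d\lambda ,
$$
so $M\in C^{k+1}$. Thus $h$ and $X$ belong to $C^{k+1}$, which completes the induction. ∎

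Proposition 3.1 now gives a smooth solution for $x\le2$ and each $\varepsilon=\mathrm e^{-L_n}$. At the center $Z/x^2=\varepsilon^{-2}$, so proper time and density there are
$$
t=-\frac{\sqrt7}2\,\varepsilon\,\mathrm e^{-2\tau},\qquad 8\pi\rho=\frac{3M(0)}{4\varepsilon^2t^2}.
$$
The stress at the center is isotropic, and $M(0)\to1$. Together with (4.9), this proves part 1 of Theorem 1. Moreover,
$$
1-\frac{2m}r=\frac47\big[S^2-x^2(S-1)^2\big]>\frac13
$$
for large $n$, since $x(S-1)\to0$ uniformly and $\inf S^2>7/12$ on the free front. This proves part 2 for $x\le2$.

### 4.5 Exterior region

For $x>1$ the level sets of $x$ are spacelike, so the continuation is an initial value problem. Near $x=2$, introduce coordinates by
$$
ds=-d\tau+\frac{\beta\,dx}{x-1},\qquad d\eta=\frac{\beta\,dx}{x^2},
$$
with $s=-\tau$ and $\eta=-\frac12$ at $x=2$. Then
$$
\bar g=H(\eta)\,ds^2-2\,ds\,d\eta,\qquad r=\mathrm e^{2s}/\Psi(\eta).\tag{4.10}
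$$
In this section a prime denotes $d/d\eta$, and $\sigma=\Psi'/\Psi$.

For a unit timelike geodesic of $\bar g$, let $k=\dot s>0$. Then $\dot\eta=\frac12(Hk+1/k)$, and $J=\frac12(Hk-1/k)$ is conserved. The angular momentum $\ell=r|p|\sqrt{1-\mu^2}$ is also conserved, and we write $\ell/\mathcal E=\mathrm e^sB(\eta,k)$. Conservation of $\mathcal E$ and $J$ means that, along geodesics,
$$
\frac{d\log B}{d\eta}=-\frac{2k^2}{1+Hk^2},\qquad\frac{d\log k}{d\eta}=-\frac{H'k^2}{1+Hk^2}.\tag{4.11}
$$
Put $I_j=\int_0^\infty B^4k^{j-1}dk$, and let $\vartheta$ be a unit vector for $g_{S^2}$. Then
$$
\begin{aligned}
8\pi T_{\eta\eta}&=\tfrac32\Psi^2I_2,&\mathrm{Ric}_{\eta\eta}&=2(\sigma'+\sigma^2),\\
56\pi T_{\vartheta\vartheta}&=\tfrac34\Psi^2I_0,&7\,\mathrm{Ric}_{\vartheta\vartheta}&=7-8\sigma+3H\sigma^2-H'\sigma-H(\sigma'+\sigma^2).
\end{aligned}
$$
These two components of $\mathrm{Ric}=8\pi T$ are therefore
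$$
\sigma'=\tfrac34\Psi^2I_2-\sigma^2,\qquad \sigma H'=7-8\sigma+3H\sigma^2-\tfrac34\Psi^2(I_0+HI_2).\tag{4.12}
$$

They imply the other components as long as $\sigma\neq0$. Indeed, by (4.12) the $(s,\eta)$-part of $G-8\pi T$ is a multiple of $ds^2$. The $\eta$-component of the Bianchi identity shows that the angular part vanishes, since $\partial_\eta r\neq0$. The other component is a homogeneous linear equation in $\eta$ for the coefficient of $ds^2$, which is zero initially.

The static solution (2.2) is given on $-1<\eta<1$ by
$$
H=1-\eta^2,\qquad\Psi=(1+\eta)^2,\qquad B=\frac{2k}{1+(1+\eta)^2k^2}.
$$

**Proposition 4.8.** *For large $n$, the solution extends smoothly to $\eta<\eta_*$, where $\eta_*\to1$ as $n\to\infty$. The functions $H,\Psi,\sigma$ are continuous up to $\eta_*$ and converge uniformly to their static values. Moreover, $H(\eta_*)=0$ and $-3\le H'\le-1$ near $\eta_*$.*

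*Proof.* For $H>0$, use $J$ in place of $k$, so that
$$
k=\frac{J+\sqrt{J^2+H}}H,\qquad\frac{dk}k=\frac{dJ}{\sqrt{J^2+H}}.
$$
Let $h=\log(B\sqrt{1+J^2})$. Then (4.11) becomes $h'=-k/\sqrt{J^2+H}$ at fixed $J$. Together with (4.12), this is a smooth ordinary differential equation for $(H,\Psi,\sigma,h)\in(0,\infty)^3\times C_b(\mathbb R)$.

Its data at $\eta=-\frac12$ converge to the static data, because $U(2)\to U_*$ and $D[\beta]\to0$ uniformly. For each $\delta>0$, the solution therefore exists on $[-\frac12,1-\delta]$ for large $n$ and converges there to the static one.

At $\eta=1-\delta$ we thus have $H\le3\delta$ and $B\le C\min(k,k^{-1})$, with $C$ independent of $\delta$. Continue the solution as long as
$$
H>0,\qquad-3\le H'\le-1,\qquad|\sigma-1|\le\tfrac12,\qquad|\Psi-4|\le1.\tag{4.13}
$$
This interval has length at most $3\delta$. By (4.11), $k$ increases along geodesics, while $B/k$ and $Bk^{2/3}$ do not. Hence
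$$
B\le C\min(k,k^{-2/3}).
$$
So $I_0$ and $I_2$ are bounded, and the contribution from $k\notin[1/\Lambda,\Lambda]$ is uniformly small for large $\Lambda$. On a geodesic ending with $k\le\Lambda$, both $\log B$ and $\log k$ change by $O(\Lambda^2\delta)$.

Choose $\Lambda$ large, then $\delta$ small, then $n$ large. It follows that $I_0$, $I_2$, $\sigma$ and $\Psi$ stay arbitrarily close to their static values at $\eta=1$. By (4.12), $H'$ stays close to $-2$. Also, $h$ is bounded as long as $H$ is bounded below. So (4.13) can fail only through $H\to0$, and this happens at some $\eta_*\le1+2\delta$.

The metric is smooth for $\eta<\eta_*$. Every null geodesic in this region crosses $\eta=-\frac12$ transversally in the past. Thus $f$ is the transport of smooth data by a smooth flow, and is smooth. ∎

In this region $1-2m/r=\frac17(4\sigma-H\sigma^2)$ is close to $\frac47$, which completes part 2 of Theorem 1. Null coordinates are given by
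$$
v=\mathrm e^s,\qquad u=-\exp\Big(s-\int\frac{2\,d\eta}H\Big).
$$
For $x\le2$ they continue as constant multiples of
$$
\mathrm e^{-\tau}(x-1)\exp\int\frac{\beta-1}{x-1}\,dx\qquad\text{and}\qquad-\mathrm e^{-\tau}\exp\int\frac{\beta\,dx}{1+x},
$$
the first being smooth by (3.5). The hypersurface $\eta=\eta_*$ is the null cone $u=0$. The metric (4.10) is continuous up to it, and $r=v^2/\Psi(\eta_*)$ on it. This proves part 3.

### 4.6 Asymptotic flatness

**The data.** Choose a spherically symmetric spacelike hypersurface which agrees with $\{\tau=0\}$ near the center, and along which $u$ stays bounded as $v\to\infty$. Then $\eta\to\eta_*$ along it, so $r(u,v)/r(0,v)\to1$. Since $2m/r\le2/3$, it contains a sphere $(u_1,v_1)$ with
$$
2m(u_1,v_1)<r_1:=r(0,v_1).
$$
Cut $f$ off smoothly in a thin layer just beyond this sphere. Keep the radial arclength and the radial component of the second fundamental form unchanged. The constraints are then ordinary differential equations for $r$ and its normal derivative, with bounded sources.

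If the layer is thin enough, we obtain $r_u<0<r_v$ throughout it, and a final mass $m_\infty<r_1/2$. Beyond the layer, the data embed in the Schwarzschild exterior by Birkhoff's theorem. We continue the hypersurface there so that it ends in a static slice. This gives regular data on a hypersurface $\Sigma\cong\mathbb R^3$.

Let $\mathcal Q$ be the quotient of the maximal future development by rotations, with metric $-\Omega^2du\,dv$. By finite speed of propagation, it agrees with the self-similar solution for $v\le v_1$, $u<0$. It contains no point with $u\ge0$, since the compact past of such a point would contain the center up to $\mathcal O$. We show that it contains
$$
\mathcal R=J^+(\Sigma)\cap\{v\ge v_1,\ u<0\}.
$$
The argument adapts those of [22, 9] to massless particles.

**Metric bounds.** Where $r_u<0<r_v$, define the nonnegative quantities
$$
N_+=\frac{4\pi rT_{vv}}{r_v^2},\qquad N_-=\frac{4\pi rT_{uu}}{r_u^2},\qquad N_0=\frac{4\pi rT_{uv}}{|r_ur_v|}.
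$$
We have $1-2m/r=4|r_ur_v|/\Omega^2$, and the Einstein equations give
$$
\begin{aligned}
2m_v&=(r-2m)(N_++N_0)r_v,&\partial_v\log(r_v/\Omega^2)&=-N_+r_v,\\
2m_u&=(r-2m)(N_-+N_0)r_u,&\partial_u\log(|r_u|/\Omega^2)&=-N_-r_u .
\end{aligned}\tag{4.14}
$$
As long as $r_u<0<r_v$, monotonicity gives $0\le m\le m_\infty$ and $r\ge r_1>2m_\infty$ in $\mathcal R\cap\mathcal Q$. So $1-2m/r$ is bounded below, and the signs persist.

By the mass equations, $\int N_+r_v\,dv$ and $\int N_-|r_u|\,du$ are at most $2m_\infty/(r_1-2m_\infty)$. The other two equations then show that $|r_u|$ varies by a uniformly bounded factor along outgoing rays, and $r_v$ along ingoing rays. In particular, $r$, $|r_u|$, $r_v$ and $\Omega$ lie between positive constants on $J^-(q)\cap\mathcal R\cap\mathcal Q$, for each $q\in\mathcal R$. We now work on such a set.

**Momentum bounds.** Along a particle orbit, let $E_+=r_vp^v$, $E_-=-r_up^u$ and $E=E_++E_-$. The angular momentum is bounded on the support of $f$. So is the product
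$$
E_+E_-=(1-2m/r)\,\frac{\ell^2}{4r^2}.
$$
With a dot denoting the affine derivative, the geodesic equation gives $\dot E=N_-E_-^2-N_+E_+^2$. Combining this with (4.14), we obtain
$$
\Big(\log\frac E{r-2m}\Big)^{\!\cdot}=(N_+-N_-)\frac{E_+E_-}E+\Big(N_0-\frac1{r-2m}\Big)(E_+-E_-).\tag{4.15}
$$
Let $t=u+v$, so that $\dot t\asymp E$. Let $\Pi(t)$ be $2$ plus the supremum of $E$ on the support of $f$ up to time $t$. Since $f$ and the tangential momenta are bounded,
$$
N_\pm\le C\int f|p|\,d^3p\le C\Pi^2,\qquad N_0\le C\int f\frac{|p_{\rm tan}|^2}{|p|}\,d^3p\le C\log\Pi .
$$
Particles enter the set through a compact past boundary, where their momenta are bounded above and below. So (4.15) gives $\Pi^2(t)\le C+C\int^t\Pi^2\log\Pi$, and $\Pi$ is bounded. Then $N_\pm$ and $d\log E/dt$ are bounded, so the support of $f$ also stays away from $p=0$.

**Continuation.** The remaining Einstein equations express $r_{uv}$ and $(\log\Omega)_{uv}$ through $r$, $r_ur_v$, $\Omega$ and $T$. A $C^k$ bound on $T$ therefore gives $C^{k+1}$ bounds on $r$ and $\Omega$, and a $C^k$ bound on the curvature. The Jacobi equation then bounds the geodesic flow, and hence $f$ and $T$, in $C^{k+1}$. By induction, all derivatives are bounded.

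Suppose that $\mathcal R\not\subset\mathcal Q$. Minimizing $u+v$ over the missing points in the past of one of them, we find $q\in\mathcal R\setminus\mathcal Q$ whose past, apart from $q$, lies in $\mathcal Q$. Take a spacelike slice of this past just below $q$, and extend it slightly within $\mathcal Q$. The bounds above are uniform as the slice approaches $q$, so local existence gives $q\in\mathcal Q$. This contradiction shows that $\mathcal R\subset\mathcal Q$.

**Null infinity.** At fixed $v$, the derivative $r_v$ is comparable to its value on $\Sigma$. Hence $r\to\infty$ along every outgoing ray. Now take an ingoing ray leaving the cone $\{u=u_1\}$ with $\dot r=-1$. By (4.14), $\dot r\le-1$ along it, so its affine length is at most
$$
\int_{u_1}^0|r_u(u,v)|\,du\le C\int_{u_1}^0|r_u(u,v_1)|\,du\le C\,r(u_1,v_1).
$$
This bound does not depend on $v$. Future null infinity is therefore incomplete, which proves part 4 and completes the proof of Theorem 1. ∎

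## 5 Discussion

### 5.1 Application of results

Theorem 1 shows that any cosmic censorship theorem for (1.1) needs a genericity assumption, even for smooth, compactly supported matter in spherical symmetry. It also shows that the bound $2m/r\le2/3$ does not prevent blow-up at the center. The function $f$ stays bounded, and the density diverges because particle energies at the center grow like $|t|^{-1/2}$. Apart from its normalization, the energy spectrum $\Phi$ is arbitrary.

### 5.2 Massive particles

Our proof does not cover particles of positive rest mass. Rest mass breaks the scaling symmetry, although its relative effect tends to zero as the energies diverge. We therefore expect asymptotically self-similar solutions with the same profiles, but we have not constructed them.

### 5.3 Stability

We have not studied stability, and our examples do not contradict the generic form of cosmic censorship. Highly relativistic static solutions have growing modes [13]. This suggests that the solutions found here are unstable, with a number of unstable directions that grows with $n$. It would be interesting to continue the sequence (4.9) down to its first member and to determine whether that solution lies on the threshold of black hole formation.
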